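\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qu}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Non-realizability of the Torelli group via the ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Markovic proved that the Torelli group of a closed surface of genus at least $6$ cannot be realized by area-preserving homeomorphisms. We give a short proof, based on the ergodic theorem and on the action of Dehn twists on the homology of a double cover. It works for any invariant probability measure, and one further step extends it to all subgroups of finite index.
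\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_g$ be the closed oriented surface of genus $g$, and let $p_g:\Homeo_+(S_g)\to\Mod(S_g)$ send a homeomorphism to its mapping class. A \emph{realization} of a subgroup $G<\Mod(S_g)$ is a homomorphism $\E:G\to\Homeo_+(S_g)$ with $p_g\circ\E=\mathrm{id}$. Markovic \cite{Mar} showed that the whole group has no realization when $g$ is large. His argument needs torsion, and Farb \cite[Question 6.6]{Farb} raised the following.

\begin{qu}\label{farb}
Can a finite index subgroup of $\Mod(S_g)$ be realized by homeomorphisms?
\end{qu}

A natural test case is the Torelli group $\I(S_g)$, the torsion-free subgroup acting trivially on $H_1(S_g;\Z)$. Chen and Markovic \cite{CM} proved that for $g\ge 6$ it has no realization in the group $\Homeo^a_+(S_g)$ of area-preserving homeomorphisms. We give a short proof of their theorem, in the following form.

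\begin{thm}\label{main}
Let $g\ge 6$. No realization of $\I(S_g)$ preserves a Borel probability measure on $S_g$. In particular, for any area form, the projection $\Homeo_+^a(S_g)\to\Mod(S_g)$ has no section over $\I(S_g)$.
\end{thm}

The proof occupies Sections 2--4. Section 5, which is not needed for Theorem \ref{main}, adds a convexity argument that settles the area-preserving case of Problem \ref{farb} for $g\geq 6$. As far as we know, this extension is new.

\begin{thm}\label{virtual}
Let $g\ge 6$. No realization of a finite index subgroup of $\I(S_g)$, or of $\Mod(S_g)$, preserves a Borel probability measure on $S_g$.
\end{thm}

Our method says nothing about realizations without an invariant measure.

\para{Previous work}
For diffeomorphisms, non-realizability of $\Mod(S_g)$ goes back to Morita \cite{Mor}. For homeomorphisms, Markovic's theorem was extended to all $g\ge2$ by Markovic--Saric \cite{MS} and reproved by Chen \cite{Chen}; see \cite{MT} for a survey. Gaifullin \cite{Gai} recently proved that the even Miller--Morita--Mumford classes are nonzero on the Torelli group in large genus. As pointed out in \cite{CM}, this rules out realizations by $C^2$ diffeomorphisms.

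The closest work is \cite{CM}, from which we take the idea of studying rotation numbers together with simple bounding pair maps. The proof there constructs an invariant annular continuum with irrational rotation number. It relies on Markovic's minimal decompositions, Moore's theorem, pseudo-Anosov shadowing, prime ends, and theorems of Poincar\'e--Birkhoff, Handel, Franks--Le Calvez and Matsumoto. None of these is used here.

Chen \cite{ChenT} and Chen--Salter \cite{CS} proved that the Birman exact sequence does not split over the Torelli group and over its finite index subgroups, respectively. This excludes realizations with a finite orbit. Following Mess, Chen and Salter use mapping classes that push a handle around the surface, and so do we. Letting an invariant measure play the role of a fixed point is familiar from cocycle rigidity; compare \cite{Kida}.

\para{Ingredients of the paper}
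Besides standard facts on curves and Dehn twists \cite{FM}, we use:
\begin{enumerate}
\item homological rotation numbers, as in Schwartzman \cite{Sch} and Pollicott \cite{Pol}, which exist by the ergodic theorem;
\item the action of the Torelli group by transvections on the homology of a double cover, that is, a Prym representation \cite{Loo};
\item the fact that every quadrilateral in a tree has two opposite sides that meet.
\end{enumerate}
The standard bounding pair map of a subsurface $Y$ rotates $Y$ once and fixes the rest of the surface, so its rotation number is essentially the indicator function of $Y$. Given a realization, we treat the rotation number as a measurable substitute for this indicator. Using (2), we show that a signed version of it on the double cover is unchanged when $Y$ is replaced by a subsurface crossing $Y$. After seven such moves $Y$ is far from where it started, and (3) then forces the rotation number to vanish. But $S$ is a union of such subsurfaces, and their rotation numbers must add up to $1$.

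\section{Rotation numbers on a closed surface}

\subsection{The definition}
Let $M=X/\Gamma$ be a closed surface with universal cover $X$ and deck group $\Gamma$, and let $\mu$ be a Borel probability measure on $M$. In this section $f,h,k$ are lifts to $X$ of $\mu$-preserving homeomorphisms of $M$. We denote the maps of $M$ by the same letters, and we regard $\Gamma$-invariant functions on $X$ as functions on $M$. Let $P_f$ be the orthogonal projection of $L^2(M,\mu)$ onto the $f$-invariant functions. The ergodic theorems of Birkhoff and von Neumann say that for bounded measurable $\varphi$, the averages $\frac1n\sum_{i<n}\varphi\circ f^i$ converge to $P_f\varphi$ almost everywhere and in $L^2$.

A \emph{primitive} of $u\in H^1(M;\R)=\Hom(\Gamma,\R)$ is a continuous function $F:X\to\R$ with $F\circ\gamma=F+u(\gamma)$ for all $\gamma\in\Gamma$. Then $F\circ f$ is a primitive of $f^*u$. If $f^*u=u$, then $F\circ f-F$ is a continuous function on $M$, and we define the \emph{rotation number}
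\[
\rho(f,u)=\lim_{n\to\infty}\frac{F\circ f^n-F}{n}=P_f(F\circ f-F)\in L^2(M,\mu).
\]
Two primitives of $u$ differ by a bounded function, so $\rho(f,u)$ does not depend on $F$. It is linear in $u$, and $\rho(\gamma f,u)=\rho(f,u)+u(\gamma)$ for $\gamma\in\Gamma$.

\subsection{Three properties}
In the first two lemmas, $F$ is a primitive of $u$ and limits are taken in $L^2$.

\begin{lem}[Commuting maps]\label{commute}
Suppose that $f$ and $k$ commute, and that $f^*u=u$, $k^*u=u+v$ and $k^*v=v$. Then $\rho(f,v)=0$, the function $\rho(f,u)$ is $k$-invariant, and
\[
\frac{F\circ (fk)^n-F\circ k^n}{n}\longrightarrow\rho(f,u).
\]
In particular, if $v=0$ then $\rho(fk,u)=\rho(f,u)+\rho(k,u)$.
\end{lem}

\begin{proof}
Since the maps commute, $f^*v=v$ and
\[
\rho(f,u)\circ k^n=\rho\big(f,(k^n)^*u\big)=\rho(f,u)+n\rho(f,v).
\]
The norm of the left side does not depend on $n$. Hence $\rho(f,v)=0$ and $\rho(f,u)$ is $k$-invariant. The limit follows from $F\circ(fk)^n-F\circ k^n=(F\circ f^n-F)\circ k^n$.
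\end{proof}

\begin{lem}[Conjugate maps]\label{conjugate}
Suppose that $k^*u=u+v$ and $k^*v=v$, and that $h^*$ fixes $u$ and $v$. If
\[
\frac{F\circ (h^{-1}kh)^n-F\circ k^n}{n}\longrightarrow s,
\]
then $\rho(h,v)=P_hs$.
\end{lem}

\begin{proof}
Since $F\circ h^{-1}-F$ is bounded, $s$ is also the limit of $\frac1n(F\circ k^n\circ h-F\circ k^n)$. As $F\circ k^n$ is a primitive of $u+nv$, the image of this function under $P_h$ is $\frac1n\rho(h,u)+\rho(h,v)$.
\end{proof}

\begin{lem}[Maps to a tree]\label{tree}
Let $q$ be a homomorphism from $\Gamma$ to the free group $\langle\alpha,\beta\rangle$, and let $u,v\in\Hom(\Gamma,\R)$ be the exponent sums of $\alpha$ and $\beta$. Suppose that $f$ and $k$ commute and that conjugation by each of them preserves $q$. Then
\[
\rho(f,u)\,\rho(k,v)=\rho(f,v)\,\rho(k,u)\quad\text{almost everywhere.}
\]
\end{lem}

\begin{proof}
Let $\mathcal T$ be the Cayley tree of $\langle\alpha,\beta\rangle$, and let $\pi:\mathcal T\to\R^2$ be its projection to the square grid, given on vertices by the exponent sums. Since $\mathcal T$ is contractible, there is a continuous $q$-equivariant map $\Phi:X\to\mathcal T$. The coordinates of $F=\pi\circ\Phi$ are primitives of $u$ and $v$. The distances from $\Phi(x)$ to $\Phi(fx)$ and to $\Phi(kx)$ are $\Gamma$-invariant, hence bounded.

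Put $A=(\rho(f,u),\rho(f,v))$ and $B=(\rho(k,u),\rho(k,v))$. By Lemma \ref{commute}, both are invariant under $f$ and $k$. The functions
\[
\delta_n(x)=\frac1n\max_{0\le i\le n}\Big(|F(f^ix)-F(x)-iA(x)|+|F(k^ix)-F(x)-iB(x)|\Big)
\]
are uniformly bounded and tend to $0$ almost everywhere. So $\delta_n+\delta_n\circ f^n+\delta_n\circ k^n$ tends to $0$ in $L^1$, and hence almost everywhere along a subsequence. Fix a point $x$ where this holds.

As $(i,j)$ runs around the boundary of the square $[0,n]^2$, join the successive points $\Phi(f^ik^jx)$ by geodesics. This gives a closed path in $\mathcal T$ with four sides. Two opposite sides meet: if the top and bottom are disjoint subtrees, then the other two sides both contain the segment joining them. Along our subsequence, the images of the four sides under $\frac1n(\pi-F(x))$ converge to the sides of the parallelogram spanned by $A(x)$ and $B(x)$. Thus two opposite sides of this parallelogram meet, and $\det(A(x),B(x))=0$.
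\end{proof}

\section{The Torelli group and a double cover}

Throughout Sections 3 and 4, we assume that $g\ge 6$ and that $\E$ is a realization of $\I(S)$ preserving a probability measure. Curves are simple and closed, a \emph{handle} is a one-holed torus, and BP stands for bounding pair. Dehn twists are supported in thin annuli, which base points always avoid.

\subsection{Lifting the realization}
Fix a nonzero class $\chi\in H^1(S;\Z/2)$, and let $M=X/\Gamma$ be the corresponding double cover of $S$. Lift the invariant measure to a probability measure $\mu$ on $M$, giving equal weight to the two sheets. Since $\I(S)$ preserves $\chi$, every lift to $X$ of an element of $\E(\I(S))$ descends to a $\mu$-preserving homeomorphism of $M$.

Choose a base point $p\in M$ and a point of $X$ above it. Let $\phi$ be a homeomorphism of $S$ which fixes the image of $p$ and represents an element of $\I(S)$. The lift of $\phi$ fixing the chosen point induces an automorphism of the deck group $\pi_1(S)$. Exactly one lift $\phi_p$ of $\E(\phi)$ induces the same automorphism, because $\E(\phi)$ is homotopic to $\phi$ and $\pi_1(S)$ has trivial center. By uniqueness, $\phi\mapsto\phi_p$ is a homomorphism which depends only on the isotopy class of $\phi$ relative to the base point. We write
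\[
\rho_p(\phi,u)=\rho(\phi_p,u),
\]
and we drop the subscripts when $p$ is understood. The same definitions apply with $S$ in place of $M$.

If $\chi$ vanishes on a curve or connected subsurface $V$, we denote its two lifts to $M$ by $V^+$ and $V^-$. We identify oriented curves with their Poincar\'e dual classes. Let $H^-\subset H^1(M;\R)$ be the $(-1)$-eigenspace of the deck involution; it has dimension $2g-2$. A curve $d$ with $\chi(d)=0$ defines a class $[d]=d^+-d^-\in H^-$. The twist $T_d$ lifts to $T_{d^+}T_{d^-}$, which acts by
\begin{equation}\label{transvection}
T_d^*u=u\pm u(d^+)\,[d]\qquad (u\in H^-).
\end{equation}

Now let $\phi=T_aT_{a'}^{-1}$ be a BP map whose curves bound a subsurface $V$ on which $\chi$ vanishes. Its lift $\hat\phi$ to $M$ is the product of the BP maps of $V^+$ and $V^-$, so it acts trivially on $H^1(M;\R)$. If $\eta$ is a path from $p$ to $p'$, then $\phi_p$ and $\phi_{p'}$ differ by the deck transformation of the loop $\hat\phi(\eta)\eta^{-1}$. Hence, for $p$ outside $V^+\cup V^-$,
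\begin{equation}\label{basepoint}
\rho_p(\phi,u)-\rho_{p'}(\phi,u)=
\begin{cases}
0 & \text{if } p'\notin V^+\cup V^-,\\
u(a^\pm) & \text{if } p'\in V^\pm,
\end{cases}
\end{equation}
for a suitable orientation of $a$. The analogous formula holds on $S$.

\subsection{Simple BP maps}

\begin{defn}
A subsurface $Y\subset S$ is \emph{simple} if it has genus one, two boundary curves $a_1,a_2$, and connected complement. Its BP map is $f_Y=T_{a_1}T_{a_2}^{-1}$. We call $Y$ \emph{admissible} if moreover $\chi$ vanishes on $Y$ but not on $S-Y$.
\end{defn}

Let $Y$ be admissible. The mapping class group of a closed surface is transitive on nonzero mod $2$ cohomology classes. Applying this to $S-Y$ with its boundary capped off, we find disjoint handles $Q_1,Q_2\subset S-Y$ with $\chi$ nonzero on each. Let $a_0\subset S-Y-Q_2$ be a band sum of $a_1$ with $\partial Q_1$. The curves $a_0,a_1,a_2$ are disjoint and homologous, and they cut $S$ into $Y$, a piece containing $Q_1$ and a piece containing $Q_2$.

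Each side of $a_0\cup a_1$ has connected preimage in $M$. So the only linear relation among the classes $a_0^\pm,a_1^\pm$ is $a_0^++a_0^-=a_1^++a_1^-$, and $[a_0]$, $[a_1]$ are independent. By \eqref{transvection}, the BP map $k=T_{a_1}T_{a_0}^{-1}$ and a suitable class $u_0\in H^-$ therefore satisfy
\begin{equation}\label{test}
u_0(a_1^+)=1,\qquad u_0(a_0^+)=0,\qquad k^*u_0=u_0\pm[a_1],\qquad k^*[a_1]=[a_1].
\end{equation}

\begin{lem}\label{direction}
Let $Y$ be admissible. If $u\in H^-$ and $u(a_1^+)=0$, then $\rho_p(f_Y,u)=0$ for every base point $p$.
\end{lem}

\begin{proof}
Choose a handle in $Y$, and $g-3$ disjoint handles in $S-Y$ on which $\chi$ vanishes. In each, take two curves meeting once. The classes $[d]$ of these $2g-4$ curves, together with $[a_1]$, are independent, so they span the hyperplane $u(a_1^+)=0$ of $H^-$. It suffices to treat these classes. Since $k$ commutes with $f_Y$, Lemma \ref{commute} and \eqref{test} give $\rho(f_Y,[a_1])=0$.

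For the others we use the following observation. Let $\phi$ be a BP map with $\chi$ zero on its curves, and let $Z$ be a side of these curves on which $\chi\neq0$. Let $R\subset Z$ be a handle on which $\chi$ vanishes, and let $d,d'\subset R$ meet once. Then
\begin{equation}\label{observation}
\rho(\phi,[d])=0.
\end{equation}
Indeed, band summing $d'$ with a curve in $Z-R$ gives a curve $e\subset Z$ which meets $d$ once and has $\chi(e)\ne0$. Let $c\subset Z$ be the boundary of a regular neighborhood of $d\cup e$. Then $T_c\in\I(S)$ commutes with $\phi$. The curves $c^+,d^+,d^-$ bound a pair of pants, and $c^+=\pm(d^+-d^-)$ in homology. By \eqref{transvection}, $T_c^*[d']=[d']\pm4[d]$ and $T_c^*[d]=[d]$. Since $\phi^*[d']=[d']$, Lemma \ref{commute} gives \eqref{observation}.

If $d\subset S-Y$, apply \eqref{observation} to $f_Y$. If $d\subset Y$, apply it to both commuting factors of $f_Y=(T_{a_1}T_{a_0}^{-1})(T_{a_0}T_{a_2}^{-1})$ and add the results. This is allowed because, for each factor, the side containing $Y$ also contains $Q_1$ or $Q_2$.
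\end{proof}

\begin{defn}
For admissible $Y$, let $s_Y=\rho_p(f_Y,u)$, where $p\notin Y^+\cup Y^-$ and $u\in H^-$ satisfies $u(a_1^+)=1$.
\end{defn}

By Lemma \ref{direction} and \eqref{basepoint}, the function $s_Y\in L^2(M,\mu)$ depends only on $Y$, up to a global sign.

\subsection{Crossing subsurfaces}
A \emph{chain} is a sequence of curves in which consecutive curves meet once and all other pairs are disjoint. The next proposition is the main step.

\begin{prop}\label{crossing}
Let $c_1,c_2,c_3,c_4$ be a chain on which $\chi$ vanishes. Let $Y$ and $Y'$ be regular neighborhoods of $c_1\cup c_2\cup c_3$ and $c_2\cup c_3\cup c_4$. Then $Y$ and $Y'$ are admissible, and $s_Y=\pm s_{Y'}$.
\end{prop}

\begin{proof}
A regular neighborhood $Z$ of $Y\cup Y'$ has genus two and connected boundary. So $\chi$ is nonzero on $S-Z$, and $Y,Y'$ are admissible. Put $f=f_Y$ and $h=f_{Y'}$. Construct $a_0$, $k$ and $u_0$ for $Y$ as above, taking $Q_1,Q_2$ outside $Z$ and the band disjoint from $Y'$. Take the base point outside $Z$.

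Let $R$ be a regular neighborhood of $c_2\cup c_3$. To see how $h$ moves curves in $S-R$, collapse the handle $R$ to a marked point $*$. Then $c_1$ and $c_4$ become loops that cross once, at $*$. The curves $a_1,a_2$ run along the two sides of $c_1$, and $h$ becomes the map that pushes $*$ around $c_4$ \cite[Fact 4.7]{FM}. Each of $a_0,a_1,a_2$ meets $c_4$ once, and the push slides such a curve along $c_4$ and across $*$; see Figure \ref{fig}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\draw[gray] (-1.2,0)--(5.8,0) node[right,black]{$c_4$};
\draw[thick] (0,-1)--(0,1);
\node[above] at (-0.1,1) {$a_0$};
\draw[thick] (2.4,-1)--(2.4,1) node[above]{$a_1$};
\draw[thick] (4.6,-1)--(4.6,1) node[above]{$a_2$};
\draw[thick,dashed,rounded corners=5pt] (0.5,1)--(0.5,0.45)--(4.1,0.45)--(4.1,-0.45)--(0.5,-0.45)--(0.5,-1);
\node[above] at (0.6,1) {$a_0'$};
\fill (3.5,0) circle (2pt);
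\node at (3.25,0.2) {$*$};
\end{tikzpicture}
\caption{A neighborhood of $c_4$ after collapsing $R$, with the left and right ends identified. The map $h^{-1}$ takes $a_1$ to $a_2$ and $a_0$ to $a_0'$.}
\label{fig}
\end{figure}

Inverting $h$ if necessary, we have $h^{-1}(a_1)=a_2$ up to isotopy. The curve $a_0'=h^{-1}(a_0)$ is disjoint from $a_0$ and $a_2$, and $a_0\cup a_0'$ bounds an annulus containing $*$. In $S$ this annulus becomes a simple subsurface $Y_0\supset R$. It is admissible, since $\chi$ vanishes on $R$ and $a_0$, and $Y_0$ misses $Q_2$. With $m=T_{a_0}T_{a_0'}^{-1}$ and $\ell=T_{a_2}T_{a_0}^{-1}$, we obtain
\begin{equation}\label{relation}
k=f\ell,\qquad h^{-1}kh=T_{a_2}T_{a_0'}^{-1}=m\ell,
\end{equation}
and both $f$ and $m$ commute with $\ell$. These relations hold relative to the base point.

The maps $f,h,m$ act trivially on $H^1(M;\R)$, so $\ell^*=k^*$. Let $F$ be a primitive of $u_0$. By \eqref{test}, we may apply Lemma \ref{commute} to the pairs $(m,\ell)$ and $(f,\ell)$. Subtracting the two limits gives
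\[
\frac{F\circ(h^{-1}kh)^n-F\circ k^n}{n}\longrightarrow\rho(m,u_0)-\rho(f,u_0)=\pm s_Y,
\]
where $\rho(m,u_0)=0$ by Lemma \ref{direction} for $Y_0$. Lemma \ref{conjugate} now yields $\rho(h,[a_1])=\pm P_hs_Y$. Since $a_1$ meets each boundary curve of $Y'$ once, the left side is $\pm s_{Y'}$. Thus
\[
s_{Y'}=\pm P_h s_Y,\qquad\text{and by symmetry}\qquad s_Y=\pm P_f s_{Y'}.
\]
It follows that $\|s_Y\|=\|s_{Y'}\|=\|P_hs_Y\|$. As $P_h$ is an orthogonal projection, $P_hs_Y=s_Y$.
\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{Outline of the proof}
Let $Y\subset S$ be any simple subsurface, and let $b$ be a curve that crosses $Y$ in a single arc joining its two boundary curves. We will show that, for a base point outside $Y$,
\begin{equation}\label{vanishing}
\rho(f_Y,b)=0\quad\text{almost everywhere on } S.
\end{equation}
A relation among simple BP maps will then give a contradiction.

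Since $g\ge6$, the change of coordinates principle gives a chain $c_1,\dots,c_{12}$ such that $Y$ is a regular neighborhood of $c_1\cup c_2\cup c_3$ and $b=c_4$. Choose $\chi$ with $\chi(c_1)=\dots=\chi(c_{11})=0$ and $\chi(c_{12})\neq0$. A regular neighborhood of $c_1\cup\dots\cup c_{11}$ has two disjoint lifts to $M$. We use them to assign the labels $\pm$, and we place $p$ outside both.

For $1\le i\le 8$, let $Y_i$ be a regular neighborhood of $c_i\cup c_{i+1}\cup c_{i+2}$, with $Y_1=Y$, and put $f_i=f_{Y_i}$. Proposition \ref{crossing}, applied seven times, gives
\begin{equation}\label{equal}
s_{Y_1}=\pm s_{Y_8}.
\end{equation}
We now construct a function $w$ that separates these two rotation numbers.

\subsection{The function $w$}
Let $W$ be a regular neighborhood of $c_1\cup\dots\cup c_5$ which contains $Y_1$ in its interior and misses $Y_8\cup c_{11}$. It has two boundary curves, each meeting $c_6$ once. Let $t$ be its BP map, and put $w=\rho_p(t,[c_6])$. By \eqref{basepoint}, for a suitable orientation of $c_6$,
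\begin{equation}\label{w}
\rho_{p'}(t,[c_6])=
\begin{cases}
w & \text{if } p'\notin W^+\cup W^-,\\
w\mp1 & \text{if } p'\in W^\pm.
\end{cases}
\end{equation}

\begin{lem}\label{local}
Almost everywhere on $M$,
\[
(w-1)\,\rho_p(f_1,c_4^+)=0,\qquad (w+1)\,\rho_p(f_1,c_4^-)=0,\qquad w\,\rho_p(f_8,c_{11}^\pm)=0.
\]
\end{lem}

\begin{proof}
Let $(i,d)$ be one of the four pairs $(1,c_4^\pm)$, $(8,c_{11}^\pm)$. Take a base point $p'$ close to $d$ and outside $Y_i^+\cup Y_i^-$. The curves $d,c_6^+,c_6^-$ are disjoint. Define $q:\pi_1(M,p')\to\langle\alpha,\beta\rangle$ by reading off the signed crossings of a loop with them: a positive crossing counts as $\alpha$ for $d$, as $\beta$ for $c_6^+$, and as $\beta^{-1}$ for $c_6^-$. The exponent sums are the classes $d$ and $[c_6]$.

The lifts of $f_i$ and $t$ to $M$ are each a product of two BP maps. Each of these four BP maps is supported in a subsurface, bounded by its two curves, which misses $p'$ and misses either $d$ or $c_6^+\cup c_6^-$. For $f_i$ take $Y_i^\pm$, and for $t$ take the side of $\partial W^\pm$ not containing $d$. Such a BP map preserves $q$. To see this, cut a loop into arcs inside and outside the subsurface. The outside arcs do not move. Along an inside arc only one letter is read, and its exponent sum is unchanged, since the BP map alters the arc by a null-homologous cycle.

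As $f_i$ and $t$ commute, Lemma \ref{tree} gives
\[
\rho_{p'}(f_i,d)\,\rho_{p'}(t,[c_6])=\rho_{p'}(f_i,[c_6])\,\rho_{p'}(t,d).
\]
The right side is zero by Lemma \ref{direction}, because $c_6$ misses $Y_i$. On the left side, $\rho_{p'}(f_i,d)=\rho_p(f_i,d)$ by \eqref{basepoint}, and the second factor is given by \eqref{w}.
\end{proof}

\subsection{Finishing the proof}
Up to sign, $s_{Y_1}=\rho(f_1,c_4^+-c_4^-)$ and $s_{Y_8}=\rho(f_8,c_{11}^+-c_{11}^-)$. Lemma \ref{local} and \eqref{equal} give
\[
\rho(f_1,c_4^++c_4^-)=\pm w\,s_{Y_1}=\pm w\,s_{Y_8}=0.
\]
The left side is the pullback to $M$ of $\rho(f_Y,b)$. This proves \eqref{vanishing}.

Finally, choose disjoint homologous curves $d_1,\dots,d_{g-1}$ that cut $S$ into $g-1$ simple subsurfaces arranged in a cycle, and a curve $b$ meeting each $d_j$ once. With indices taken mod $g-1$, the BP maps $\phi_j=T_{d_j}T_{d_{j+1}}^{-1}$ commute and satisfy
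\[
\phi_1\phi_2\cdots\phi_{g-1}=1.
\]
Place the base point $p$ in the subsurface between $d_1$ and $d_2$. By \eqref{vanishing}, $\rho_p(\phi_j,b)=0$ for $j\neq1$. By \eqref{vanishing} and the change of base point formula \eqref{basepoint} on $S$, we have $\rho_p(\phi_1,b)=\pm1$. But by Lemma \ref{commute} these rotation numbers add up to $\rho_p(1,b)=0$. This contradiction proves Theorem \ref{main}. \qed

\section{Finite index subgroups and the proof of Theorem \ref{virtual}}

It is enough to consider a normal subgroup $G$ of finite index $N$ in $\I(S)$. Suppose that $\E$ is a realization of $G$ preserving a probability measure. For $\phi$ in the Torelli group, define $\rho_p(\phi,u)=\frac1N\rho_p(\phi^N,u)$. Lemma \ref{direction}, Lemma \ref{local} and the last paragraph of Section 4 use only relations among commuting elements, so their proofs apply with every map replaced by its $N$th power. It remains to prove \eqref{vanishing}. By Lemma \ref{local}, it suffices to show that $s_{Y_1}=0$.

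Return to the setting of Proposition \ref{crossing}, and put $k_j=h^{-j}k^Nh^j\in G$. Conjugate \eqref{relation} by $h^j$ and take $N$th powers. Since $h$ acts trivially on $H_1(M;\R)$, the same computation as before gives
\[
\frac{F\circ k_{j+1}^n-F\circ k_j^n}{n}\longrightarrow\pm N s_{h^{-j}(Y)}.
\]
Summing over $0\le j<N$ and applying Lemma \ref{conjugate} to $k^N$ and $h^N$, we get
\begin{equation}\label{average}
s_{Y'}=P_{h^N}\Big(\frac1N\sum_{j=0}^{N-1}\pm s_{h^{-j}(Y)}\Big).
\end{equation}

Now take the chain of Section 4. Let $\mathcal Y$ be the set of subsurfaces $\psi(Y_i)$, where $1\le i\le 8$ and $\psi$ represents an element of $\I(S)$. If $\psi$ represents an element of $G$, then for $V\in\mathcal Y$ the functions $s_{\psi(V)}$ and $\pm s_V$ differ by composition with a lift of $\E(\psi)$, and so have the same norm. Hence $\|s_V\|$ takes finitely many values on $\mathcal Y$. Let the maximum be attained at $\psi(Y_i)$.

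Apply \eqref{average} with $Y'=\psi(Y_i)$ and with $Y$ a neighbor $\psi(Y_{i\pm1})$ in $\mathcal Y$. No summand has norm larger than $\|s_{Y'}\|$. By strict convexity of the $L^2$ norm, every summand equals $s_{Y'}$. The term $j=0$ gives $s_Y=\pm s_{Y'}$, so the neighbor is also maximal. Continuing along the chain, we find that $s_{\psi(Y_1)}=\pm s_{\psi(Y_8)}$ has maximal norm. Lemma \ref{local}, applied to the image of the chain under $\psi$, provides a function $w$ with
\[
s_{\psi(Y_1)}=w^2s_{\psi(Y_1)}=\pm w^2s_{\psi(Y_8)}=0.
\]
So the maximum is zero, and in particular $s_{Y_1}=0$. \qed

\end{document}
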